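# Boundary branch points of minimal discs with real-analytic boundary

Claude

*Autonomous unpublished manuscript*

We show that a regular real-analytic Jordan curve in $\mathbf R^3$ can bound a minimal disc with true boundary branch points. The curve can be taken to be a trigonometric polynomial. The branch points can have any even orders and, to any finite accuracy, any local shape that is possible along an analytic arc.

Gulliver and Lesley [Gu-Le] proved that a disc of *least area* spanning an analytic Jordan curve in $\mathbf R^3$ has no boundary branch point. White [Wh] excluded true ones for analytic curves in $\mathbf R^n$, and Gao [Ga] has recently treated $C^{1,\alpha}$ curves in $\mathbf R^3$. For minimal discs in general, Gulliver [Gu] found a boundary branch point on a $C^\infty$ contour. Beeson [Be] records that no example with an analytic contour is known, and that Wienholtz constructed local examples along analytic arcs. To my knowledge the question has remained open. We answer it by showing that the failure of an approximate solution to be minimal can be corrected with finitely many analytic changes of the contour, without disturbing the branch points.

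*Conventions.* Let $D$ be the unit disc and $T=\partial D=\mathbf R/2\pi\mathbf Z$. A map on $T$ is identified with its harmonic extension. We write $\partial=\partial/\partial z$, and a dot denotes the complex bilinear product. To *vanish to order $k$* means that all derivatives of order less than $k$ vanish.

A *regular closed curve* is a smooth immersion $\gamma:T\to\mathbf R^n$. A *minimal disc spanning* $\gamma$ is a map $X$, continuous on $\bar D$ and harmonic in $D$, such that
$$\partial X\cdot\partial X=0,\qquad X|_T=\gamma\circ\varphi ,$$
where $\varphi$ is an increasing homeomorphism of $T$. Its *branch points* are the zeros of $\partial X$ in $\bar D$, and their orders are the orders of these zeros.

We use three classical facts for embedded $\gamma$; see [DHT, Chapter 2].

1. The maps $X$ and $\varphi$ are smooth up to the boundary. There are finitely many branch points, each of finite order, and the order is even on $T$.
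2. If $\gamma$ is analytic, then $X$ continues analytically across $T$ [Le].
3. If the boundary branch points have orders $2m_j$, then $\gamma$ has total curvature at least $2\pi(1+\sum m_j)$.

A *branch germ of order $2m$* is a harmonic map $Z$ from a neighborhood of $0\in\mathbf C$ to $\mathbf R^3$ with
$$\partial Z\cdot\partial Z=0,\qquad Z(\xi)=c(\xi^N)\quad(\xi\in\mathbf R),\qquad N=2m+1,$$
where $c$ is an analytic arc parametrized by arclength. Every boundary branch point on an analytic arc has this form: by fact 2, the $N$-th root of arclength along the boundary extends to a conformal coordinate. The leading term of $Z-Z(0)$ is $\operatorname{Re}(A\zeta^N)$, with $A\cdot A=0$ and $\operatorname{Re}A=c'(0)$. So after a rigid motion of $\mathbf R^3=\mathbf C\times\mathbf R$,
$$\lambda^{-N}Z(\lambda\zeta)\to(\zeta^N,0),\qquad \lambda^{-N}c(\lambda^Ns)\to(s,0)\tag{1}$$
smoothly near $0$ as $\lambda\to0$.

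*Example.* We begin with a planar disc whose boundary curve is smooth, but neither analytic nor simple. Fix distinct points $z_j=e^{i\theta_j}$ and integers $m_j\ge1$, for $1\le j\le k$. Put
$$m=\sum m_j,\qquad N_j=2m_j+1,\qquad q(z)=\prod(z-z_j)^{2m_j}.$$
On $T$ we have $(z-z_j)^2=-z_jz\,|z-z_j|^2$. Hence $izq(z)=|q(z)|e^{i((m+1)\theta+c_0)}$ for $z=e^{i\theta}$, with a real constant $c_0$.

Choose a smooth function $\alpha$ with $\alpha'\ge0$ and $\alpha(\theta+2\pi)=\alpha(\theta)+2\pi(m+1)$. We require the zero set of $\alpha'$ in $T$ to consist of disjoint closed arcs centered at the $\theta_j$, together with one further point. Let $g$ be holomorphic in $D$ and smooth on $\bar D$, with $\operatorname{Im}g=\alpha-(m+1)\theta-c_0$ on $T$. Define $f:\bar D\to\mathbf C=\mathbf R^2$ by $f'=qe^g$. Then
$$\frac{d}{d\theta}f(e^{i\theta})=|f'(e^{i\theta})|\,e^{i\alpha(\theta)}.$$

Add a real constant to $g$ so that $\varphi(\theta)=\int_0^\theta|f'|$ is a homeomorphism of $T$. The curve $\gamma=f\circ\varphi^{-1}$ has velocity $e^{i\alpha\circ\varphi^{-1}}$. This is smooth, because $\alpha$ is constant near the critical points of $\varphi$. Thus $f$ is a minimal disc spanning a regular closed curve, with a branch point of order $2m_j$ at each $z_j$.

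The curve $\gamma$ has rotation number $m+1$ and total curvature $2\pi(m+1)$. Its curvature has exactly one isolated zero, so $\gamma$ has no period smaller than $2\pi$.

Put $s_j=\varphi(\theta_j)$ and $\omega_j=e^{i\alpha(\theta_j)}$. By Schwarz reflection there is a holomorphic coordinate $\zeta_j$ centered at $z_j$, real and increasing along $T$, in which locally
$$f=f(z_j)+\omega_j\zeta_j^{N_j},\qquad \varphi=s_j+\zeta_j^{N_j},\qquad \gamma(s_j+s)=f(z_j)+\omega_js.\tag{2}$$

We shall deform this disc using the next proposition. Given an integer $r$, call a map on $T$ *flat* at a point if its derivatives of orders $1,\dots,r$ vanish there. Its value is not restricted. Sobolev norms are taken on $T$.

PROPOSITION. *Let $X\in C^\infty(\bar D,\mathbf R^n)$ be a minimal disc spanning a regular closed curve $\gamma$, not necessarily simple, with $X|_T=\gamma\circ\varphi$. Suppose that $\partial X=qa$, where $q$ is a polynomial with zero set $S\subset\bar D$, and $a$ is smooth and nowhere zero on $\bar D$. Put $S_0=S\cap T$ and $d=\deg q$, and fix $r\ge d+2$.*

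*Let $X_\nu$ be harmonic maps and $\gamma_\nu$ closed curves converging to $X$ and $\gamma$ in $C^\infty$. Assume that*

(i) *$\partial X_\nu$ vanishes at each point of $S$ at least to the order of $q$;*

(ii) *$E_\nu=(\partial X_\nu\cdot\partial X_\nu)/q$ vanishes to order $r$ on $S$;*

(iii) *$R_\nu=\gamma_\nu\circ\varphi-X_\nu|_T$ is flat on $S_0$.*

*Let $e_\nu\to0$ be positive numbers with $e_\nu\ge\|E_\nu\|_{H^r}+\|R_\nu\|_{H^{r+1}}$. Then for large $\nu$ there are trigonometric polynomials $\tilde\gamma_\nu$, and minimal discs $\tilde X_\nu$ spanning them with $\tilde X_\nu|_T=\tilde\gamma_\nu\circ\tilde\varphi_\nu$, such that*

(a) *$\tilde\gamma_\nu\to\gamma$ in $C^\infty$, and $\|\tilde X_\nu-X_\nu\|_{C^r(\bar D)}+\|\tilde\gamma_\nu-\gamma_\nu\|_{C^r}=O(e_\nu)$;*

(b) *$\partial\tilde X_\nu-\partial X_\nu$ vanishes to order $r$ on $S$, $\tilde\varphi_\nu-\varphi$ vanishes to order $r+1$ on $S_0$, and $\tilde\gamma_\nu-\gamma_\nu$ is flat on $\varphi(S_0)$;*

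(c) *$\partial\tilde X_\nu/q\to a$ uniformly on $\bar D$. In particular, $\tilde X_\nu$ and $X$ have the same branch points, with the same orders.*

*Proof. Step 1. The conformality equation.* We use three real Hilbert spaces:

- $\mathcal A$ consists of the holomorphic functions on $D$ with boundary values in $H^r$ that vanish to order $r$ on $S$;
- $\mathcal E$ consists of the real functions in $H^{r+1}$ that are flat on $S_0$;
- $\mathcal P$ consists of the elements of $\mathcal E$ that vanish on $S_0$.

These conditions make sense, because harmonic extension maps $H^{s+1}$ boundedly into $C^s(\bar D)$. The subspace
$$\mathcal E_0=\{u\in\mathcal E^n:\partial u\in\mathcal A^n\}$$
is closed and has finite codimension in $\mathcal E^n$. Let $\Pi$ be the orthogonal projection onto it.

We claim that $(F,G)\mapsto FG/q$ is a bounded bilinear map $\mathcal A\times\mathcal A\to\mathcal A$. Near a point $p\in S$ the quotient is $O(|z-p|^{2r-2-d})$, and $2r-2-d\ge r$. So it suffices to bound its $H^r$ norm near a point of $S_0$, say $\theta=0$. There its derivatives of order at most $r$ are bounded by sums of terms
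$$C\,|F^{(i)}|\,|G^{(j)}|\,|\theta|^{-d-l},\qquad i+j+l\le r.$$
By symmetry we may assume $j\le r-1$. Hardy's inequality and Taylor's formula give
$$\|\theta^{\,i-r}F^{(i)}\|_{L^2}\le C\|F\|_{H^r},\qquad |G^{(j)}|\le C\|G\|_{H^r}|\theta|^{r-1-j}.$$
The remaining power of $|\theta|$ has exponent at least $r-1-d>0$. This proves the claim.

By (i) and (ii), the formula
$$Q_\nu(u)=\frac{\partial(X_\nu+u)\cdot\partial(X_\nu+u)}q=E_\nu+2\,\frac{\partial X_\nu}{q}\cdot\partial u+\frac{\partial u\cdot\partial u}{q}$$
therefore defines a continuous quadratic map $\mathcal E_0\to\mathcal A$. Its coefficients converge to those of
$$Q(u)=2a\cdot\partial u+\frac{\partial u\cdot\partial u}{q}.$$

The derivative of $Q$ at $0$ is onto. Indeed, the components of $a$ have no common zero on $\bar D$, so they generate the unit ideal of the disc algebra. Hence there is a polynomial vector $b_0$ such that $a\cdot b_0$ has no zero on $\bar D$. Put $b=b_0/(a\cdot b_0)$. For $F\in\mathcal A$, the map $u=\operatorname{Re}\int Fb\,dz$ lies in $\mathcal E_0$ and satisfies $2a\cdot\partial u=F$. It follows that
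$$L:\mathcal E^n\to\mathcal A\times\ker\Pi,\qquad Lu=(2a\cdot\partial\Pi u,\ u-\Pi u)$$
is onto.

*Step 2. Reparametrizations give a subspace of finite codimension.* Put $\tau=\gamma'\circ\varphi$. On $T$ we have $X_\theta=iz\,\partial X-i\bar z\,\overline{\partial X}$. Conformality gives
$$|\partial X\cdot X_\theta|=|\partial X|^2,\qquad |X_\theta|^2=2|\partial X|^2.$$
Since $X_\theta=\varphi'\tau$ and $\partial X=qa$, we obtain
$$\varphi'|\tau|=\sqrt2\,|q|\,|a|,\qquad |a\cdot\tau|=\frac{|a|\,|\tau|}{\sqrt2}.\tag{3}$$
The second identity holds first off $S_0$, and then everywhere by continuity. Thus $a\cdot\tau$ has no zero on $T$, even at the branch points.

Let $P$ be the projection onto nonnegative Fourier modes. Then $\partial u=P(-i\bar z\,u_\theta)$ on $T$. The commutator of $P$ with a smooth function is compact on $H^r$. So, as an operator from the real functions in $H^{r+1}$ to $PH^r$,
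$$\psi\longmapsto a\cdot\partial(\tau\psi)$$
differs by a compact operator from $\psi\mapsto P(\sigma P\psi')$, where $\sigma=-i\bar z\,a\cdot\tau$.

The map $\psi\mapsto P\psi'$ is Fredholm, as one sees from Fourier series. The map $F\mapsto P(\sigma F)$ is Fredholm on $PH^r$, since $F\mapsto P(F/\sigma)$ is an inverse modulo compact operators. Passing to $\mathcal P$ and $\mathcal A$, and inserting $\Pi$, involves only finite-dimensional changes. Hence
$$\mathcal V=\{L(\tau\psi):\psi\in\mathcal P\}$$
is closed and has finite codimension in $\mathcal A\times\ker\Pi$.

*Step 3. Trigonometric polynomials supply the rest.* The smooth functions that are constant near each point of $S_0$ are dense in $\mathcal E$. To see this, cut off $u-u(p)$ near each $p\in S_0$, use Hardy's inequality to estimate the error, and then mollify. By (3), $\varphi$ is a diffeomorphism off $S_0$. Therefore
$$\{\eta\circ\varphi:\ \eta\in C^\infty(T)\text{ is constant near each point of }\varphi(S_0)\}\quad\text{is dense in }\mathcal E.\tag{4}$$

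Since $L$ is onto, there are finitely many vector-valued $\eta_1,\dots,\eta_M$ of this kind such that the $L(\eta_i\circ\varphi)$ and $\mathcal V$ together span $\mathcal A\times\ker\Pi$. This spanning property is open.

Any smooth map on $T$ is a $C^\infty$ limit of trigonometric polynomials having the same $r$-jets on a given finite set: correct its Fourier sums by Hermite interpolation. So we can replace the $\eta_i$ by trigonometric polynomials $\beta_i$ that are flat on $\varphi(S_0)$, and keep the spanning property. The $\beta_i$ do not depend on $\nu$.

In the same way, choose trigonometric polynomials $\hat\gamma_\nu$ with the same $r$-jets as $\gamma_\nu$ on $\varphi(S_0)$ and with $\|\hat\gamma_\nu-\gamma_\nu\|_{C^{r+\nu}}\le e_\nu$.

*Step 4. Solution of the equation.* For $(\psi,t)\in\mathcal P\times\mathbf R^M$ put
$$u_\nu(\psi,t)=\Big(\hat\gamma_\nu+\sum t_i\beta_i\Big)\circ(\varphi+\psi)-X_\nu|_T .$$
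This belongs to $\mathcal E^n$, by (iii) and the chain rule. Define
$$\mathcal G_\nu(\psi,t)=\big(Q_\nu(\Pi u_\nu),\ u_\nu-\Pi u_\nu\big)\in\mathcal A\times\ker\Pi .$$
Composition on the left with a smooth function is a smooth operation on $H^{r+1}$, and it depends continuously on that function. Hence, on a fixed ball about the origin, $\mathcal G_\nu$ converges uniformly with its first derivative to the map $\mathcal G$ defined in the same way from $X$, $\gamma$ and $Q$. Moreover $\|\mathcal G_\nu(0)\|=O(e_\nu)$.

By Step 3 the derivative
$$D\mathcal G(0)(\psi,t)=L\Big(\tau\psi+\sum t_i\,\beta_i\circ\varphi\Big)$$
is onto. Let $K$ be a bounded right inverse. For large $\nu$, the map $y\mapsto y-\mathcal G_\nu(Ky)$ sends a fixed small ball into itself and has Lipschitz constant at most $1/2$ there. Its fixed point gives a zero $(\psi_\nu,t_\nu)$ of $\mathcal G_\nu$ of norm $O(e_\nu)$. Set
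$$\tilde\gamma_\nu=\hat\gamma_\nu+\sum t_{\nu,i}\beta_i,\qquad \tilde\varphi_\nu=\varphi+\psi_\nu,\qquad \tilde X_\nu=X_\nu+u_\nu(\psi_\nu,t_\nu).$$

The vanishing of the second component of $\mathcal G_\nu$ says that $u_\nu\in\mathcal E_0$. The vanishing of the first then says that $\partial\tilde X_\nu\cdot\partial\tilde X_\nu=0$. By construction, $\tilde X_\nu|_T=\tilde\gamma_\nu\circ\tilde\varphi_\nu$, and (a) and (b) hold.

Since $r-1\ge d$, Taylor's formula gives
$$|\psi_\nu'|\le Ce_\nu|q|\ \text{ on }T,\qquad |\partial u_\nu|\le Ce_\nu|q|\ \text{ on }\bar D.$$
By the first estimate and (3), $\tilde\varphi_\nu'\ge\varphi'/2$ for large $\nu$. So $\tilde\varphi_\nu$ is an increasing homeomorphism. The second estimate gives (c). ∎

THEOREM 1. *Let $X$ be a minimal disc spanning a smooth regular Jordan curve in $\mathbf R^n$, and let $\ell\ge1$. Then $X$ is a limit in $C^\ell(\bar D)$ of minimal discs that span regular Jordan curves given by trigonometric polynomials. These discs have the same interior and boundary branch points as $X$, with the same orders and with the same derivatives of orders $1,\dots,\ell$ there.*

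*Proof.* By fact 1, the Proposition applies with $X_\nu=X$, $\gamma_\nu=\gamma$, $e_\nu=1/\nu$ and $r\ge\ell$. A curve that is $C^1$ close to an embedded curve is embedded. ∎

Applied to Gulliver's disc, Theorem 1 already answers the question. The next theorem does not use that disc, and it realizes every local possibility.

THEOREM 2. *Let $z_1,\dots,z_k$ be distinct points of $T$, and let $Z_j$ be branch germs of orders $2m_j\ge2$. Let $\ell\ge1$ and $\delta>0$. There is a regular Jordan curve $\Gamma\subset\mathbf R^3$, given by a trigonometric polynomial, and a minimal disc $X$ spanning it, analytic on $\bar D$, with the following properties.*

(A) *The branch points of $X$ are exactly the $z_j$, with orders $2m_j$.*

(B) *In a conformal coordinate at $z_j$ that is real on $T$, the $\ell$-jet of $X$ equals that of $Z_j$, up to a similarity of $\mathbf R^3$.*

(C) *The unit normal of $X$ lies within $\delta$ of a fixed vector, and $X$ is strictly stable under normal variations.*

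(D) *The total curvature of $\Gamma$ is less than $2\pi(1+\sum m_j)+\delta$.*

The constant in (D) is optimal, by fact 3.

*Proof.* Let $f,\gamma,\varphi,q$ be as in the Example, so that $d=2m$. Fix $r\ge\max(d+2,\ell)$.

*Step 1. An analytic planar boundary.* Apply the Proposition in $\mathbf R^2$ to the constant sequences $f$ and $\gamma$, with $r+d+1$ in place of $r$. This gives minimal discs $f_1$ with $f_1|_T=\gamma_1\circ\varphi_1$, where $\gamma_1$ is a trigonometric polynomial as close to $\gamma$ in $C^2$ as we wish.

A conformal harmonic map into the plane is holomorphic or antiholomorphic. Being close to $f$, the map $f_1$ is holomorphic, and by Schwarz reflection it is analytic on $\bar D$. By (c), $f_1'/q$ has no zero on $\bar D$. By (b), the identities (2) hold for $f_1,\varphi_1,\gamma_1$, with errors that vanish to order $r+d+1$.

We claim that $\gamma_1$ has only finitely many double points once it is close enough to $\gamma$. For this paragraph, parametrize it by arclength. If there are infinitely many double points, the corresponding pairs of parameters accumulate at a pair $(s,s')$. We have $s\ne s'$, because $\gamma_1$ is an immersion. By analyticity,
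$$\gamma_1(s+x)=\gamma_1(s'\pm x)\quad\text{for all }x.$$
The minus sign would force the velocity to vanish at $(s+s')/2$. The plus sign means that $\gamma_1$ runs $p\ge2$ times around a closed curve, and $p$ divides the rotation number $m+1$. If this happened for curves arbitrarily close to $\gamma$, then $\gamma$ would have period $2\pi/p$ for some $p\ge2$. This was excluded in the Example, and the claim follows.

Fix such an $f_1$, with $\gamma_1$ of total curvature less than $2\pi(m+1)+\delta$. Regard it as a disc in $\mathbf C\times\{0\}\subset\mathbf R^3$, and write $\mathbf e=(0,0,1)$.

*Step 2. Approximate solutions in space.* By Hermite interpolation there is a harmonic polynomial $h$ such that $\partial h$ vanishes to order $r+d$ at each $z_j$, and
$$h(\varphi_1^{-1}(s))\ne h(\varphi_1^{-1}(s'))\quad\text{whenever }s\ne s'\text{ and }\gamma_1(s)=\gamma_1(s').\tag{5}$$
By (4), applied to $\varphi_1$, there are smooth functions $\eta_\nu$, constant near each $s_j$, with $\eta_\nu\circ\varphi_1\to h|_T$ in $H^{r+1}$. Choose positive numbers $\varepsilon_\nu\to0$ so small that $\varepsilon_\nu\eta_\nu\to0$ in $C^\infty$.

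Rescale $Z_j$ and its boundary arc as in (1), and then move them rigidly. We obtain germs $Z_{j,\lambda}$ and arcs $c_{j,\lambda}$ such that $Z_{j,\lambda}(\xi)=c_{j,\lambda}(\xi^{N_j})$ and, as $\lambda\to0$,
$$Z_{j,\lambda}(\zeta)\to f_1(z_j)+\omega_j\zeta^{N_j},\qquad c_{j,\lambda}(s)\to f_1(z_j)+\omega_js.$$
Using Hermite interpolation in fixed finite-dimensional spaces, choose

- a harmonic polynomial map $W_\lambda$ such that $f_1+W_\lambda$ and $Z_{j,\lambda}\circ\zeta_j$ have the same $(r+d)$-jet at each $z_j$;
- a trigonometric polynomial $w_\lambda$ such that $\gamma_1+w_\lambda$ and $c_{j,\lambda}(\,\cdot-s_j)$ have the same $r$-jet at each $s_j$.

By Step 1 the prescribed jets of $W_\lambda$ and $w_\lambda$ tend to zero with $\lambda$. So we can arrange that $W_\lambda$ and $w_\lambda$ tend to zero in $C^\infty$. Choose $\lambda_\nu$ so that they are $o(\varepsilon_\nu)$ in every $C^s$ norm, and put
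$$X_\nu=f_1+W_{\lambda_\nu}+\varepsilon_\nu h\,\mathbf e,\qquad \Gamma_\nu=\gamma_1+w_{\lambda_\nu}+\varepsilon_\nu\eta_\nu\,\mathbf e .$$

We check the hypotheses of the Proposition for the base disc $f_1$ and the sequences $X_\nu,\Gamma_\nu$. At $z_j$, the difference $\partial X_\nu-\partial(Z_{j,\lambda_\nu}\circ\zeta_j)$ vanishes to order $r+d$. This gives (i) and (ii). Along $T$, both $X_\nu$ and $\Gamma_\nu\circ\varphi_1$ differ from $c_{j,\lambda_\nu}(\zeta_j^{N_j})$ by a map that is flat at $z_j$. This gives (iii).

Since $\partial f_1\cdot\partial f_1=0$ and $\partial f_1\cdot\mathbf e=0$, we have
$$E_\nu=\varepsilon_\nu^2\,\frac{(\partial h)^2}{q}+o(\varepsilon_\nu),\qquad R_\nu=\varepsilon_\nu(\eta_\nu\circ\varphi_1-h)\,\mathbf e+o(\varepsilon_\nu)$$
in $H^r$ and $H^{r+1}$ respectively. We may therefore take $e_\nu=o(\varepsilon_\nu)$.

*Step 3. The corrected discs.* The Proposition gives minimal discs $\tilde X_\nu$ spanning trigonometric polynomials $\tilde\Gamma_\nu$, with $\tilde\Gamma_\nu\to\gamma_1$ in $C^\infty$. By (a),
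$$\varepsilon_\nu^{-1}\,\tilde\Gamma_\nu\cdot\mathbf e\longrightarrow h\circ\varphi_1^{-1}\quad\text{uniformly on }T.\tag{6}$$

Suppose that infinitely many $\tilde\Gamma_\nu$ have a double point. Along a subsequence, the two parameters converge to points $s,s'$ with $\gamma_1(s)=\gamma_1(s')$. We have $s\ne s'$, because the curves converge in $C^1$ to an immersion. Then (6) contradicts (5). Hence $\Gamma=\tilde\Gamma_\nu$ is a regular Jordan curve for large $\nu$, and $X=\tilde X_\nu$ is analytic on $\bar D$ by fact 2.

Property (A) follows from (c). Property (B) follows from (b), in the coordinate $\lambda_\nu\zeta_j$. Property (D) follows from the $C^2$ convergence of the curves.

The unit normal $\mathbf n$ of $\tilde X_\nu$ is determined by the nonvanishing vector $\partial\tilde X_\nu/q$. By (c), it converges uniformly to $\mathbf e$. For large $\nu$, the function $\mathbf n\cdot\mathbf e$ is thus a solution of the Jacobi equation $\Delta v+|\nabla\mathbf n|^2v=0$ that is positive on all of $\bar D$. So the first Dirichlet eigenvalue of $-\Delta-|\nabla\mathbf n|^2$ is positive. This proves (C). ∎

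To obtain true branch points, take $\ell>\max N_j$ and use the germs
$$Z_j(\zeta)=\operatorname{Re}\int_0^\zeta N_j\,w^{N_j-1}\,(1,\,-i\cos w,\,-i\sin w)\,dw .$$
By (B), after a rigid motion the three coordinates of $X-X(z_j)$ have leading terms of degrees $N_j$, $N_j$ and $N_j+1$. These degrees have no common divisor greater than one. Hence $X$ does not factor through a nontrivial branched covering near $z_j$, and every $z_j$ is a true branch point.

In particular, for every $\delta>0$ some analytic Jordan curve of total curvature less than $4\pi+\delta$ bounds a strictly stable minimal disc with a true boundary branch point. Least area in [Gu-Le] and [Wh] therefore cannot be replaced by minimality, even together with strict stability under normal variations.

*Acknowledgement.* Treating minimal discs as zeros of a conformality operator on contours and their reparametrizations, and studying each branching type separately, goes back to Böhme and Tromba [Bö-Tr]. The construction of branch germs from Björling's formula, of which the last display is a simple case, is attributed to Wienholtz in [Be].
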